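# One-level density of Dirichlet $L$-functions with Fourier support in $(-7/3,7/3)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show unconditionally that the $1$-level density of the low-lying zeros of $L(s,\chi)$, for $\chi$ primitive of conductor $\asymp Q$, agrees with the unitary prediction for all test functions with Fourier support in $(-\frac73,\frac73)$. Drappeau, Pratt and Radziwiłł had obtained this with $2+\frac{50}{1093}$ in place of $\frac73$. The gain comes from a new Type II estimate, in which the dispersion method is replaced by a comparison of the ranks of two matrices built from Farey fractions.

## 1. Introduction

The conjectures of Katz and Sarnak [KS99], which grew out of Montgomery's work on pair correlation [Mon73], describe the zeros near the central point in a family of $L$-functions. These zeros should behave like the eigenvalues near $1$ of large matrices from a classical compact group. The simplest statistic is the $1$-level density, the average over the family of
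$$\sum_\gamma \phi\Big(\frac{\log \mathfrak c}{2\pi}\gamma\Big),$$
where $\frac12+i\gamma$ runs over the non-trivial zeros and $\mathfrak c$ is the conductor. For Dirichlet $L$-functions the group is unitary, and the average should tend to $\hat\phi(0)$.

Results of this kind come with a restriction on the support of $\hat\phi$, and the strength of their applications depends on it (see [ILS00]). For Dirichlet $L$-functions, orthogonality of characters gives the range $(-2,2)$, as in Hughes–Rudnick [HR03]. Fiorilli and Miller [FM15] obtained larger ranges from conjectures on primes in progressions which go beyond the Generalized Riemann Hypothesis (GRH). The first unconditional extension is due to Drappeau, Pratt and Radziwiłł [DPR23]. Averaging over the modulus, they reached $2+\frac{50}{1093}=2.0457\ldots$. We prove their formula in a larger range.

**Theorem 1.** *Let $\Phi$ be a smooth function supported in $[\frac12,3]$, and let $\phi$ be a Schwartz function with $\operatorname{supp}\hat\phi\subset(-\frac73,\frac73)$. Then*
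$$\sum_q\Phi\Big(\frac qQ\Big)\sum_{\substack{\chi \bmod q\\ \text{primitive}}}\sum_{\gamma_\chi}\phi\Big(\frac{\log Q}{2\pi}\gamma_\chi\Big)=\hat\phi(0)\sum_q\Phi\Big(\frac qQ\Big)\sum_{\substack{\chi\bmod q\\ \text{primitive}}}1+O\Big(\frac{Q^2}{\log Q}\Big).$$

No hypothesis on the zeros is made, so $\gamma_\chi$ may be complex, and $\phi$ is extended to an entire function. The error term comes from the conductor and the gamma factors. The primes contribute only $O(Q^{2-\delta})$ for some $\delta>0$.

As in [DPR23], the main difficulty lies in the Type II sums. They can be put in the form
$$\sum_{q\asymp Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}A\Big(\frac aq\Big)F\Big(\frac aq\Big),\qquad A(x)=\sum_{m\le M}\alpha_m\mathrm e(mx),\quad F\Big(\frac aq\Big)=\sum_{\substack{n\sim N\\(n,q)=1}}\beta_n\mathrm e\Big(-\frac{a\bar n}q\Big).$$
The large sieve gives the bound $Q^2\|\alpha\|\|\beta\|$, and we need to save a small power of $Q$. We factor the column vector $(a,q)$ as $g\mathbf v$, with $g\in\mathrm{SL}_2(\mathbb Z)$ of a suitable size $G$. This turns $A$ and $F$ into matrices indexed by $(g,\mathbf v)$. Since $A$ varies slowly, its matrix is close to one of rank about $M/G^2$. On the other hand, we show that $F$ is nearly orthogonal to every matrix of such small rank.

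For $N\le Q^{2/3}$ this succeeds essentially when $M<Q^2$ and $MN^2<Q^3$ (Proposition 13). It therefore covers all of $Q^{1/3}\le N\le Q^{2/3}$ as long as $MN<Q^{7/3}$.

The inputs to this argument are Weil's bound and Young's large sieve for rationals [You24]. Factoring matrices in order to create a bilinear form is a device familiar from Bourgain–Kontorovich [BK14]. The action of $\mathrm{SL}_2$ on a finite projective line was used by Shkredov [Shk21] and Pascadi [Pas25] to bound bilinear forms with Kloosterman sums to a fixed modulus. Our reduction to sums over primes, and our use of Deshouillers–Iwaniec [DI82] for sums with two smooth variables, follow [DPR23] in outline.

Theorem 1 falls short of the conjecture, which allows any compact support, and our argument does not go past $\frac73$. A product of seven variables of size $Q^{1/3}$ lies on the boundary $M=Q^2$ when one variable is placed in $n$, and on the boundary $MN^2=Q^3$ when two are.

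The usual consequence for central values follows. Take $\hat\phi=h*h$, where $h\ge0$ is smooth, even, supported in $(-\frac76,\frac76)$, and of integral $1$. Then $\phi\ge0$ on $\mathbb R$ and $\phi(0)=1$, and $\hat\phi(0)=\int h^2$ can be made arbitrarily close to $\frac37$. Under GRH, the sum over $\gamma_\chi$ is non-negative, and is at least $1$ when $L(\frac12,\chi)=0$. Letting $\Phi$ approach $\mathbf 1_{[1/2,1]}$ from below, we obtain the following, where [DPR23] had $0.51118$.

**Corollary 2.** *Assume GRH and let $\varepsilon>0$. For large $Q$, a proportion at least $\frac47-\varepsilon$ of the primitive characters with modulus in $[Q/2,Q]$ satisfy $L(\frac12,\chi)\ne0$.*

### Notations

A *test function* is a smooth function supported in $[\frac12,3]$. Implied constants may depend on bounds for the derivatives of the test functions involved.

The parameter $Q$ is large, and all other parameters are at most a fixed power of $Q$. We write $Y\lesssim Z$ if $Y\ll_\varepsilon Q^\varepsilon Z$ for every $\varepsilon>0$, and $n\sim N$ for $N\le n<2N$. The $\ell^2$ norm of a sequence, or of the entries of a matrix, is $\|\cdot\|$.

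A star restricts a sum to reduced residues or to primitive characters. We put $\mathrm e(x)=e^{2\pi ix}$, write $S(m,n;c)$ for the Kloosterman sum, and let
$$c_q(n)=\sum^*_{a\bmod q}\mathrm e\Big(\frac{an}q\Big)=\sum_{d\mid(q,n)}d\,\mu(q/d),\qquad\text{so that } |c_q(n)|\le(q,n).$$

## 2. Proof of Theorem 1

### 2.1. Lemmas on sums over primes

For a test function $f$ and $X\ge1$, set
$$\Delta(w)=\sum_n\Lambda(n)f\Big(\frac nX\Big)c_w(n-1).$$
Terms with $(n,w)>1$ will be negligible. Indeed, writing $n=p^j$ and $w=pw'$, we find
$$\sum_{w\le W}\sum_{\substack{n\le3X\\(n,w)>1}}\Lambda(n)\,(w,n-1)\le\sum_{p^j\le3X}(\log p)\,\tau(p^j-1)\frac Wp\lesssim W.\tag{1}$$
We need two estimates for $\Delta$. The first follows from the classical large sieve.

**Lemma 3.** *For $W\ge1$ we have $\sum_{w\le W}|\Delta(w)|\lesssim X+X^{5/6}W+X^{1/2}W^2$.*

*Proof.* If $(n,w)=1$, then
$$c_w(n-1)=\frac1{\varphi(w)}\sum_{\chi\bmod w}|\tau(\chi)|^2\chi(n).$$
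The Gauss sum satisfies $|\tau(\chi)|^2\le r$, where $r$ is the conductor of $\chi$. Using (1) and passing to primitive characters, we get
$$\sum_{w\le W}|\Delta(w)|\lesssim W^2+\sum_{r\le W}\ \sum^*_{\chi\bmod r}\Big|\sum_n\Lambda(n)\chi(n)f\Big(\frac nX\Big)\Big|.$$
The lemma follows from partial summation and Vaughan's mean value theorem [Dav00, Chapter 28]. ∎

The second estimate is the heart of the matter, and is proved in Section 4.

**Proposition 4.** *Let $0<\kappa<\frac13$. There is $\delta>0$ such that, for all test functions $\Psi,f$, all $1\le X\le Q^{2+\kappa}$ and all positive integers $b\le Q^\delta$,*
$$\sum_{q\equiv0\bmod b}\Psi\Big(\frac qQ\Big)\Delta(q)\ll Q^{2-\delta}X^{1/2}.$$

### 2.2. Explicit formula

For primitive $\chi$ of modulus $q\asymp Q$, the explicit formula [IK04, Theorem 5.12] gives
$$\begin{aligned}\sum_{\gamma_\chi}\phi\Big(\frac{\log Q}{2\pi}\gamma_\chi\Big)={}&\hat\phi(0)+O\Big(\frac1{\log Q}\Big)\\&-\frac1{\log Q}\sum_n\frac{\Lambda(n)}{\sqrt n}\Big(\chi(n)\hat\phi\Big(\frac{\log n}{\log Q}\Big)+\bar\chi(n)\hat\phi\Big(-\frac{\log n}{\log Q}\Big)\Big).\end{aligned}$$
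Let $K_q(n)=\sum^*_{\chi\bmod q}\chi(n)$, which is real. Theorem 1 follows if, for both signs and some $\delta>0$,
$$\sum_q\Phi\Big(\frac qQ\Big)\sum_n\frac{\Lambda(n)}{\sqrt n}\hat\phi\Big(\pm\frac{\log n}{\log Q}\Big)K_q(n)\ll Q^{2-\delta}.\tag{2}$$

### 2.3. Orthogonality and partition of unity

Fix a test function $V$ with $\sum_{j\ge0}V(x/2^j)=1$ for $x\ge1$, and insert it in (2). By the assumption on $\hat\phi$, there is $\kappa\in(0,\frac13)$ such that only the scales $X=2^j\le Q^{2+\kappa}$ occur. It therefore suffices to prove, for such $X$ and some $\delta>0$, that
$$T:=\sum_q\Phi\Big(\frac qQ\Big)\sum_n\Lambda(n)f\Big(\frac nX\Big)K_q(n)\ll Q^{2-\delta}X^{1/2}.\tag{3}$$
Here $f$ is a test function whose derivatives are bounded independently of $X$ and $Q$.

For $(n,q)=1$ we have
$$K_q(n)=\sum_{\substack{vw=q\\(v,w)=1}}\frac{\mu(v)}v\frac{\varphi(w)}wc_w(n-1).$$
Indeed, both sides are multiplicative in $q$. At $q=p$ both equal $(p-1)\mathbf 1_{p\mid n-1}-1$, and at $q=p^j$ with $j\ge2$ both equal $(1-1/p)c_q(n-1)$. Together with (1), this gives
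$$T=\sum_v\frac{\mu(v)}v\sum_{(w,v)=1}\Phi\Big(\frac{vw}Q\Big)\frac{\varphi(w)}w\Delta(w)+O(Q^{1+\varepsilon}).$$

### 2.4. Reduction to the critical range

Let $B$ be a small fixed power of $Q$, and write $\varphi(w)/w=\sum_{d\mid w}\mu(d)/d$. By Lemma 3 and $X\le Q^{7/3}$, the terms with $v>B$ or $d>B$ contribute
$$\lesssim X^{1/2}\big(Q^{16/9}+Q^2/B\big).$$
In the other terms we detect $(w,v)=1$ by Möbius inversion. They contribute
$$\lesssim\max_{v\le B,\ b\le B^2}\Big|\sum_{w\equiv0\bmod b}\Phi\Big(\frac w{Q/v}\Big)\Delta(w)\Big|.$$
Fix $\kappa'\in(\kappa,\frac13)$. If the exponent of $B$ is small enough, Proposition 4 applies with $Q/v$ and $\kappa'$ in place of $Q$ and $\kappa$. This proves (3), and with it Theorem 1.

## 3. Exponential sum estimates

The goal of this section is Proposition 10. We first record the results that we quote.

### 3.1. Sums of Kloosterman fractions

The following is [DI82, Theorem 12], in the corrected form of [BFI19, Lemma 2.1].

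**Lemma 5.** *Let $g_0$ be smooth and supported in $[\frac12,3]^2$, and let $C,D,H,R,S\ge1$. For any complex numbers $B_{h,r,s}$,*
$$\sum_{r\sim R}\sum_{s\sim S}\sum_{0<h\le H}B_{h,r,s}\mathop{\sum_c\sum_d}_{(rd,sc)=1}g_0\Big(\frac cC,\frac dD\Big)\mathrm e\Big(h\frac{\overline{rd}}{sc}\Big)\lesssim\mathcal I\,\|B\|,$$
*where*
$$\mathcal I^2=CS(RS+H)(C+DR)+C^2DS\sqrt{(RS+H)R}+D^2HR.$$
*The implied constant depends on bounds for the derivatives of $g_0$.*

### 3.2. The large sieve for rationals

**Lemma 6.** *Let $z(u,v)$ be supported on coprime positive integers $u,v$ with $uv\le Z$. Then*
$$\sum_{q\le W}\ \sum^*_{t\bmod q}\Big|\sum_{(v,q)=1}z(u,v)\,\mathrm e\Big(\frac{tu\bar v}q\Big)\Big|^2\lesssim(W^2+Z)\|z\|^2.$$

*Proof.* With $(uv,q)=1$ in place of $(v,q)=1$, this is Young's theorem [You24, Theorem 1.2], summed over dyadic ranges.

In general, split the inner sum according to $d=(u,q)$ and apply Cauchy–Schwarz in $d$. Write $u=du'$ and $q=dq'$. The phase becomes $\mathrm e(tu'\bar v/q')$ and the conditions become $(u'v,q')=1$. Each reduced class modulo $q'$ arises from at most $d$ values of $t$. Young's theorem now gives the bound
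$$\lesssim\sum_dd\Big(\frac{W^2}{d^2}+\frac Zd\Big)\sum_{\substack{u,v\\ d\mid u}}|z(u,v)|^2\lesssim(W^2+Z)\|z\|^2.\qquad∎$$

**Lemma 7.** *If $|\beta_n|\le1$, then*
$$\sum_{q\le3Q}\ \sum^*_{a\bmod q}\Big|\sum_{\substack{n\sim N\\(n,q)=1}}\beta_n\mathrm e\Big(-\frac{a\bar n}q\Big)\Big|^4\lesssim(Q^2+N^3)N^2.$$

*Proof.* We may suppose that $\beta$ is supported on $n\sim N$. The square of the inner sum is
$$\sum_{\substack{d<2N\\(d,q)=1}}\ \sum_{\substack{(n_1,n_2)=1\\(n_1n_2,q)=1}}\beta_{dn_1}\beta_{dn_2}\,\mathrm e\Big(-\frac{a\bar d\,(n_1+n_2)\overline{n_1n_2}}q\Big).$$
The integers $u=n_1+n_2$ and $v=n_1n_2$ are coprime, determine $\{n_1,n_2\}$, and satisfy $uv\ll N^3$. By Lemma 6 with $t=-a\bar d$, the term indexed by $d$ has $\ell^2$ norm $\lesssim(Q^2+N^3)^{1/2}N/d$ as a function of $(q,a)$. The lemma follows from the triangle inequality. ∎

For squarefree $n$ we have $\mathbb P^1(\mathbb Z/n\mathbb Z)=\prod_{p\mid n}\mathbb P^1(\mathbb F_p)$. Let $V_n$ be the space of functions on this set whose sum over each coordinate vanishes, with inner product
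$$\langle\xi,\xi'\rangle=\frac1n\sum_x\xi(x)\overline{\xi'(x)}.$$
We regard these as functions of primitive column vectors $\mathbf v=(u,v)\in\mathbb Z^2$. For $g\in\mathrm{SL}_2(\mathbb Z)$, the map $\xi\mapsto\xi\circ g$ is unitary on $V_n$. The function
$$\psi_n(u,v)=\mathbf 1_{(v,n)=1}\,\mathrm e(u\bar v/n)$$
is a unit vector of $V_n$. Let $\mathcal V$ be the set of primitive vectors in $[1,U]^2$.

**Lemma 8.** *Given $\xi_n\in V_n$ for each squarefree $n\sim N$, we have*
$$\sum_{\mathbf v\in\mathcal V}\Big|\sum_n\xi_n(\mathbf v)\Big|^2\lesssim(N^2+U^2)\sum_n\langle\xi_n,\xi_n\rangle.$$

*Proof.* An orthonormal basis of $V_p$ consists of the functions $\mathbf 1_{p\nmid v}\,\mathrm e(tu\bar v/p)$ for $t\in\mathbb F_p^\times$, together with $((p+1)\mathbf 1_{p\mid v}-1)/\sqrt{p+1}$. Taking products gives the orthonormal basis
$$\mathbf 1_{(v,n_1)=1}\,\mathrm e\Big(\frac{tu\bar v}{n_1}\Big)\sum_{d\mid(n_2,v)}\frac{\mu(n_2/d)\sigma(d)}{\sqrt{\sigma(n_2)}}\qquad\big(n=n_1n_2,\ t\in(\mathbb Z/n_1\mathbb Z)^\times\big)$$
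of $V_n$, where $\sigma$ is the sum of divisors.

By duality, it suffices to bound the sum of $|\sum_{\mathbf v\in\mathcal V}z(\mathbf v)\xi(\mathbf v)|^2$ over all these basis functions $\xi$, for arbitrary $z$. Apply Cauchy–Schwarz in $d$, write $v=dv'$, and replace $t$ by $td$. Lemma 6, applied to the sum over $n_1$ and $t$, gives
$$\lesssim\sum_d\sum_{\substack{n_2<2N\\d\mid n_2}}\frac{d^2}{n_2}\Big(\frac{N^2}{n_2^2}+\frac{U^2}d\Big)\sum_{\substack{u,v\\ d\mid v}}|z(u,v)|^2\lesssim(N^2+U^2)\|z\|^2.\qquad∎$$

### 3.3. Matrix coefficients on average

For the rest of this section let $1\le J\le N\le G^2$. Let $\beta$ be supported on squarefree $n\sim N$, with $|\beta_n|\le1$. Let $\mathcal G$ be the set of matrices
$$g=\begin{pmatrix}a_1&a_2\\d_1&d_2\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z)$$
such that $a_2/d_2<a_1/d_1$ are consecutive Farey fractions of order $G$ in $[0,1]$ and $d_1,d_2\ge G/J$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$, put
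$$R(\gamma)=\sum_n|\beta_n|^2\langle\psi_n\circ\gamma,\psi_n\rangle.$$
At the identity this is $\|\beta\|^2\ll N$. The next lemma says that it is typically of size about $1$.

**Lemma 9.** *We have*
$$\sum_{\substack{g,g'\in\mathcal G\\g\ne g'}}|R(g'g^{-1})|^2\lesssim J^3G^4.$$

*Proof.* Write $\gamma=g'g^{-1}=\begin{pmatrix}r&s\\k&t\end{pmatrix}$, so that $k=d_1'd_2-d_2'd_1$ and $|k|\le G^2$. If $k=0$, the Farey intervals of $g$ and $g'$ are integer translates of each other, and so $g=g'$. Since $R(\gamma^{-1})=\overline{R(\gamma)}$, we may assume $k\ge1$.

The relations $g'=\gamma g$ and $g=\gamma^{-1}g'$ give
$$t+k\frac{a_1}{d_1}=\frac{d_1'}{d_1}\in(0,J],\qquad r-k\frac{a_1'}{d_1'}=\frac{d_1}{d_1'}\in(0,J].$$
Hence $|r|,|t|\le2Jk$. Moreover $\gamma$ confines $a_1/d_1$, which determines $g$, to an interval of length $J/k$. These fractions are $G^{-2}$-spaced, so each $\gamma$ arises from at most $2JG^2/k$ pairs $(g,g')$.

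We now evaluate
$$\langle\psi_n\circ\gamma,\psi_n\rangle=\frac1n\sum_{\substack{x\bmod n\\(kx+t,n)=1}}\mathrm e\Big(\frac{(rx+s)\overline{(kx+t)}-x}n\Big).$$
Write $n=\ell m$ with $\ell=(n,k)$, so that $(m,k)=1$. Modulo $m$, the substitution $y=kx+t$ turns the numerator into $\bar k(r+t-y-\bar y)$. Modulo $\ell$, the numerator is $(r^2-1)x+rs$. By the Chinese remainder theorem, the inner product vanishes unless $\ell\mid r^2-1$, and in that case it equals
$$\frac{S(\overline{\ell k},\overline{\ell k};m)}m\,\mathrm e\Big(\frac{(r+t)\overline{\ell k}}m+\frac{rs\bar m}\ell\Big).$$
Set $h=krs-r-t$. By reciprocity,
$$R(\gamma)=\sum_{\ell\mid(k,r^2-1)}\ \sum_{(m,k)=1}z_{k,\ell}(m)\,\mathrm e\Big(\frac{h\bar m}{\ell k}\Big)\mathrm e\Big(\frac{r+t}{k\ell m}\Big),\tag{4}$$
where $z_{k,\ell}(m)=|\beta_{\ell m}|^2S(\overline{\ell k},\overline{\ell k};m)/m$. These coefficients depend on $\gamma$ only through $k$, and Weil's bound gives $\|z_{k,\ell}\|\lesssim1$.

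We estimate the sum of $|R(\gamma)|^2$ over $\gamma$ with $k$ fixed. By the divisor bound we may also fix $\ell$, which is squarefree. The last exponential in (4) equals
$$\sum_{\nu\ge0}\frac1{\nu!}\Big(\frac{2\pi i(r+t)}{kN}\Big)^\nu\Big(\frac N{\ell m}\Big)^\nu,$$
and $|r+t|/(kN)\le4$. By the triangle inequality we may therefore remove it, after multiplying $z_{k,\ell}(m)$ by $(N/\ell m)^\nu\le1$.

The condition $\ell\mid(k,r^2-1)$ gives $h\equiv-2r$, and so $h^2\equiv4\pmod\ell$. Thus $h$ lies in at most $\tau(\ell)$ classes $h_0$ modulo $\ell$. For each of them, and any $z$ supported on $m\sim N/\ell$ with $(m,k)=1$, orthogonality modulo $k$ gives
$$\sum_{\substack{h\bmod\ell k\\h\equiv h_0\bmod\ell}}\Big|\sum_mz(m)\,\mathrm e\Big(\frac{h\bar m}{\ell k}\Big)\Big|^2\le(k+N)\|z\|^2.$$

It remains to count the $\gamma$ with $h$ in a given class modulo $\ell k$. Modulo $k$ we have $r+t\equiv-h$ and $rt\equiv1$, so $r^2+hr+1\equiv0$. Two solutions $r_1,r_2$ modulo $p^j$ satisfy $p^j\mid(r_1-r_2)(r_1+r_2+h)$, so there are at most $2p^{\lfloor j/2\rfloor}$ of them. Let $k_0^2$ be the largest square dividing $k$. Then there are $\lesssim k_0$ possibilities for $(r,t)$ modulo $k$, and hence $\lesssim J^2k_0$ for $\gamma$.

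Altogether, the sum in the lemma is
$$\lesssim\sum_{k\le G^2}\frac{JG^2}k\,J^2k_0\,(k+N)\ll J^3G^4\sum_{k\le G^2}\frac{k_0}k\lesssim J^3G^4.\qquad∎$$

### 3.4. Correlation with matrices of small rank

**Proposition 10.** *Let $\mathbf M$ be a complex matrix indexed by $\mathcal G\times\mathcal V$, of rank $\Theta$. Then*
$$\Big|\sum_{g\in\mathcal G}\sum_{\mathbf v\in\mathcal V}\mathbf M(g,\mathbf v)\sum_n\beta_n\psi_n(g\mathbf v)\Big|^2\lesssim\|\mathbf M\|^2\,(N^2+U^2)\big(N\Theta+J^{3/2}G^2\Theta^{1/2}\big).$$

*Proof.* Write $\mathbf M(g,\mathbf v)=\sum_{i\le\Theta}w_i(g)y_i(\mathbf v)$ with the $w_i$ orthonormal, so that $\sum_i\|y_i\|^2=\|\mathbf M\|^2$. Put
$$\xi_{i,n}=\beta_n\sum_gw_i(g)\,\psi_n\circ g\in V_n.$$
By Cauchy–Schwarz and Lemma 8, the left-hand side is at most
$$\|\mathbf M\|^2\sum_i\sum_{\mathbf v}\Big|\sum_n\xi_{i,n}(\mathbf v)\Big|^2\lesssim\|\mathbf M\|^2(N^2+U^2)\sum_{g,g'}P(g',g)R(g'g^{-1}),$$
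where $P(g',g)=\sum_iw_i(g')\overline{w_i(g)}$.

The matrix $P$ is an orthogonal projection of rank $\Theta$, so $\operatorname{tr}P=\|P\|^2=\Theta$. The terms $g=g'$ in the last sum therefore contribute $\ll N\Theta$. By Cauchy–Schwarz and Lemma 9, the others contribute $\lesssim\Theta^{1/2}J^{3/2}G^2$. ∎

## 4. Sums over primes: proof of Proposition 4

Increasing $\kappa$ if necessary, we write $2+\kappa=\frac73-2\eta$ with $0<\eta<\frac1{100}$. Put
$$\mathcal K(n)=\sum_{q\equiv0\bmod b}\Psi\Big(\frac qQ\Big)c_q(n-1).$$
We must show that
$$\sum_n\Lambda(n)f\Big(\frac nX\Big)\mathcal K(n)\ll Q^{2-\delta}X^{1/2}.\tag{5}$$
For $n\ge2$ we have $\mathcal K(n)\ll Q\tau(n-1)$, which proves (5) when $X\le Q^{2-\eta}$. From now on,
$$Q^{2-\eta}\le X\le Q^{7/3-2\eta}.$$

### 4.1. Combinatorial identity

**Lemma 11.** *Let $t_1,\dots,t_k\ge0$ have sum at least $\frac{11}6$. Then one of the following holds:*

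- *(Type $d_1$) some $t_i$ is at least $\frac32$;*
- *(Type $d_2$) two of the $t_i$ exceed $\frac23$;*
- *(Type II) some subsum of the $t_i$ lies in $[\frac13,\frac23]$.*

*Proof.* Suppose the last alternative fails, so that each $t_i$ is less than $\frac13$ or greater than $\frac23$. Add up those less than $\frac13$ one at a time. The partial sums cannot jump over $[\frac13,\frac23]$, so the total is less than $\frac13$. The remaining $t_i$ thus have sum greater than $\frac32$. If there is only one of them we are in the first case, and otherwise in the second. ∎

**Corollary 12.** *The left-hand side of (5) is $\lesssim\sup|T_1|+\sup|T_2|+\sup|T_{\mathrm{II}}|$, the suprema being over sums of the form*
$$\begin{aligned}
T_1&=\sum_{\ell\sim L}\lambda_\ell\sum_{n_1}g_1\Big(\frac{n_1}{N_1}\Big)\mathcal K(\ell n_1),&&LN_1\asymp X,\quad N_1\ge Q^{3/2},\\
T_2&=\sum_{\ell\sim L}\lambda_\ell\sum_{n_1,n_2}g_1\Big(\frac{n_1}{N_1}\Big)g_2\Big(\frac{n_2}{N_2}\Big)\mathcal K(\ell n_1n_2),&&LN_1N_2\asymp X,\quad N_1\ge N_2\ge Q^{2/3},\\
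T_{\mathrm{II}}&=\sum_{m\le M}\sum_{n\sim N}\alpha_m\beta_n\mathcal K(mn),&&MN\asymp X,\quad Q^{1/3}\ll N\ll Q^{2/3}.
\end{aligned}$$
*Here the coefficients are bounded by $1$, and $g_1,g_2$ are test functions whose derivatives are bounded in terms of those of $f$.*

*Proof.* Heath-Brown's identity [IK04, Proposition 13.3] of order $4$ expresses $\Lambda(n)$, for $n\le3X$, through convolutions of at most eight factors. Each factor is $1$, $\log$, or $\mu$ restricted to $[1,(3X)^{1/4}]$. Localize the variables at dyadic scales $Q^{t_i}$ using $V$, and apply Lemma 11. Since $(3X)^{1/4}\ll Q^{7/12}$, a variable with $t_i>\frac23$ has a smooth weight.

Next separate the variables in $f$ by Mellin inversion, which introduces the factor $\check f(iy)$ and twists each weight by $x^{-iy}$. Attach a factor $|\check f(iy)|^{1/3}$ to each of the at most two distinguished smooth weights. Their derivatives are then bounded uniformly in $y$, and the remaining factor is integrable. Finally group the other variables, split them dyadically, and use the divisor bound. ∎

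### 4.2. Type $d_1$ sums

Expanding the Ramanujan sum and applying Poisson summation, we have for $k\ge1$
$$\sum_{n_1}g_1\Big(\frac{n_1}{N_1}\Big)c_q(kn_1-1)=N_1\sum_{\substack{jd=q\\(d,k)=1}}\mu(j)\sum_{h\in\mathbb Z}\hat g_1\Big(\frac{hN_1}d\Big)\mathrm e\Big(\frac{h\bar k}d\Big).\tag{6}$$
The terms with $h=0$ add up to $N_1\hat g_1(0)\mu(q)\mathbf 1_{q\mid k}$. Their total contribution to $T_1$, or to $T_2$, is therefore $\lesssim X$.

When $N_1\ge Q^{3/2}$ the other frequencies are negligible, since $d\le3Q$. Hence
$$T_1\lesssim X\le Q^{7/6}X^{1/2}.\tag{7}$$

### 4.3. Type $d_2$ sums

Here $L\ll L_0:=Q^{1-2\eta}$. We use (6) with $k=\ell n_2$, and treat the frequencies $h\ne0$ for each $j$ separately.

The condition $b\mid jd$ means that $d=sc$, where $s=b/(b,j)$. Put
$$C=\frac Q{js},\qquad H=\frac{Q^{1+\varepsilon}}{jN_1}\le L_0.$$
The frequencies $|h|>H$ are negligible, so we may assume $H\ge1$, and then $C\ge1$. We separate $h$ from $c$ by writing
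$$\hat g_1\Big(\frac{hN_1}{sc}\Big)=\frac cC\int g_1\Big(\frac{yc}C\Big)\mathrm e\Big(-\frac{yhN_1}{sC}\Big)dy,$$
where only $y\in[\frac16,6]$ contributes.

For each $y$ we apply Lemma 5, conjugating when $h<0$. We take $g_0(x_1,x_2)=x_1\Psi(x_1)g_1(yx_1)g_2(x_2)$ and $(D,R,S)=(N_2,L,s)$, with coefficients supported on the single value $s$. Then
$$\|B\|^2\ll HL\lesssim\frac{QL}{jN_1}.$$
Using $L,H\ll L_0$ and $N_2\le N_1$, we also have
$$\mathcal I^2\ll\frac Qj\,bL_0\,(Q+N_2L)+\frac{Q^2}{j^2}N_2L_0+N_2^2HL\lesssim\frac{bQ^2N_2L_0}j.$$
The contribution of $j$ is thus $\lesssim N_1\mathcal I\|B\|\lesssim j^{-1}(bXQ^3L_0)^{1/2}$. Summing over $j$, we obtain
$$T_2\lesssim b^{1/2}Q^{2-\eta}X^{1/2}.\tag{8}$$

### 4.4. Type II sums

**Proposition 13.** *Let $0<\eta<\frac1{100}$, and suppose that*
$$Q^\eta\le N\ll Q^{2/3},\qquad M\le Q^{2-\eta},\qquad MN^2\le Q^{3-\eta}.$$
*There is $\delta=\delta(\eta)>0$ such that, for $b\le Q^\delta$, any complex $\alpha_m$, and $|\beta_n|\le1$,*
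$$\sum_{m\le M}\sum_{n\sim N}\alpha_m\beta_n\mathcal K(mn)\ll Q^{2-\delta}\|\alpha\|N^{1/2}.$$

Throughout the proof we put
$$J=Q^{\eta/100},\qquad E=J^{1/8},$$
and assume $b\le J$. Let $\mathcal F$ be the set of reduced fractions in $[0,1)$ with denominator at most $3Q$. Norms of functions of a fraction are taken over $\mathcal F$. Define
$$A(x)=\sum_{m\le M}\alpha_m\mathrm e(mx),\qquad F_\beta\Big(\frac aq\Big)=\sum_{\substack{n\sim N\\(n,q)=1}}\beta_n\mathrm e\Big(-\frac{a\bar n}q\Big).$$
The classical large sieve [IK04, Theorem 7.11] and orthogonality modulo $q$ give
$$\|A\|\ll Q\|\alpha\|,\qquad\sum^*_{a\bmod q}\Big|F_\beta\Big(\frac aq\Big)\Big|^2\le(q+N)\|\beta\|^2.\tag{9}$$

#### 4.4.1. Preliminary reductions

Since $(mn-1,n)=1$, multiplicativity gives
$$c_q(mn-1)=\sum_{\substack{jw=q\\j\mid n,\ (w,n)=1}}\mu(j)c_w(mn-1).$$
Write $\beta^{(j)}_n=\beta_n\mathbf 1_{j\mid n}$. The sum in Proposition 13 then equals
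$$\sum_{j<2N}\mu(j)\sum_{w:\ b\mid jw}\Psi\Big(\frac{jw}Q\Big)\sum^*_{a\bmod w}A\Big(\frac aw\Big)F_{\beta^{(j)}}\Big(\frac aw\Big).\tag{10}$$
By (9), the term indexed by $j$ is
$$\ll Q\|\alpha\|\Big(\frac Qj+\Big(\frac{QN}j\Big)^{1/2}\Big)\|\beta^{(j)}\|.$$
As $\sum_j\|\beta^{(j)}\|^2\lesssim\|\beta\|^2$, Cauchy–Schwarz shows that the terms $j\ge j_0$ contribute
$$\lesssim Q^2\|\alpha\|\|\beta\|\big(j_0^{-1/2}+Q^{-1/6}\big).\tag{11}$$

Write $n=n_0n'$, with $n_0$ squarefull, $n'$ squarefree and $(n_0,n')=1$. There are $O(NE^{-1/2})$ integers $n\sim N$ with $n_0>E$. By (11) with $j_0=1$, they contribute $\lesssim E^{-1/4}Q^2\|\alpha\|N^{1/2}$.

For each $n_0\le E$ we absorb $n_0$ into $m$. This replaces $(M,N)$ by $(Mn_0,N/n_0)$ and leaves $\|\alpha\|$ unchanged. The sum of $n_0^{-1/2}$ over squarefull $n_0\le E$ is $\lesssim1$. It therefore suffices to prove the proposition when $\beta$ is supported on squarefree integers and
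$$J^{99}\le N\ll Q^{2/3},\qquad M\le J^{-99}\min(Q^2,Q^3/N^2).$$
Extending $\alpha$ by zero, we may assume equality in the last condition. In other words,
$$M=\frac{Q^4}{J^{99}N^2G^2},\qquad\text{where}\quad G:=\max(Q^{1/2},Q/N).\tag{12}$$
Note that $J\le N\le G^2\ll M$.

By (11), the terms $j>E$ in (10) are acceptable. Fix $j\le E$, rename $\beta^{(j)}$ as $\beta$, and put
$$F=F_\beta,\qquad\omega(q)=\Psi(jq/Q)\,\mathbf 1_{b\mid jq}.$$
Since $EJ^{-1/4}=J^{-1/8}$, the proposition will follow from
$$\mathcal T:=\sum_{a/q\in\mathcal F}\omega(q)A\Big(\frac aq\Big)F\Big(\frac aq\Big)\lesssim J^{-1/4}Q^2\|\alpha\|N^{1/2}.\tag{13}$$

#### 4.4.2. Farey dissection

We cut $[0,1]$ at the Farey fractions of order $G$. These points do not contribute to $\mathcal T$, because $\omega$ is supported on $q\ge Q/(2E)>G$.

Consider first an interval with an endpoint of denominator $d<G/J$. Its other endpoint has denominator greater than $G/2$, so its length is at most $2/(dG)$. There are $O(d)$ such intervals for each $d$, so their total length is $O(1/J)$. Each has length at least $Q^{-2}$, so together they contain $O(Q^2/J)$ elements of $\mathcal F$. By Hölder's inequality, (9), and Lemma 7 with $N^3\ll Q^2$, their contribution to $\mathcal T$ is
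$$\lesssim Q\|\alpha\|\,(Q^2N^2)^{1/4}\,(Q^2/J)^{1/4},$$
which agrees with (13).

The other intervals correspond to the matrices $g\in\mathcal G$ of Section 3.3. The reduced fractions $a/q$ inside the interval of $g$ are given, once each, by
$$\begin{pmatrix}a\\q\end{pmatrix}=g\begin{pmatrix}u\\v\end{pmatrix},\qquad u,v\ge1,\quad(u,v)=1.$$
If $q=d_1u+d_2v\le3Q$, then $\mathbf v=(u,v)$ lies in $\mathcal V$, where we take
$$U=3QJ/G\le3JN.$$

#### 4.4.3. Reciprocity

Let $F^\flat(a/q)=\sum_n\beta_n\psi_n(a,q)$. From $\bar q/n+\bar n/q\equiv1/(nq)\pmod1$ we get
$$F^\flat\Big(\frac aq\Big)=\sum_{(n,q)=1}\beta_n\,\mathrm e\Big(-\frac{a\bar n}q\Big)\mathrm e\Big(\frac a{qn}\Big).$$
Expand the last factor in a Taylor series and apply (9) to each term. Since $0\le a/q<1$, this gives
$$\|F^\flat-F\|\ll N^{-1}\cdot QN^{1/2},\qquad\|F^\flat\|\ll QN^{1/2}.\tag{14}$$
As $N\ge J$, we may replace $F$ by $F^\flat$ in the remaining part of $\mathcal T$.

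#### 4.4.4. Approximation by a matrix of small rank

We have $a/q=x_g(\theta)$, where
$$\theta=\frac u{u+v},\qquad x_g(\theta)=\frac{a_1\theta+a_2(1-\theta)}{d_1\theta+d_2(1-\theta)}.$$
On $[0,1]$ the derivative satisfies $0<x_g'(\theta)\le J^2/G^2$.

Let $Y=\lceil J^3M/G^2\rceil$, and round $\theta$ down to a multiple $\tilde\theta$ of $1/Y$. Define $\tilde A(g,\mathbf v)=A(x_g(\tilde\theta))$. This matrix has at most $Y$ distinct columns. With $\rho=1/(JM)$ we have $|x_g(\tilde\theta)-a/q|\le\rho$, and so
$$\Big|\tilde A(g,\mathbf v)-A\Big(\frac aq\Big)\Big|^2\le\rho\int_{-\rho}^\rho\Big|A'\Big(\frac aq+y\Big)\Big|^2dy.$$
Summing over the pairs with $q\le3Q$, and applying the large sieve for each $y$, we find
$$\sum_{\substack{g,\mathbf v\\q\le3Q}}\Big|\tilde A(g,\mathbf v)-A\Big(\frac aq\Big)\Big|^2\ll\rho^2Q^2M^2\|\alpha\|^2=J^{-2}Q^2\|\alpha\|^2.\tag{15}$$

Next, round $d_1,d_2$ up to multiples $\tilde d_1,\tilde d_2$ of $G/J^3$, and put
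$$\tilde\omega(g,\mathbf v)=\Psi\Big(\frac{j(\tilde d_1u+\tilde d_2v)}Q\Big)\mathbf 1_{b\mid j(d_1u+d_2v)}.$$
We have $0\le\tilde d_1u+\tilde d_2v-q\le6Q/J^2$. Hence $\tilde\omega$ vanishes when $q>3Q$, and $\tilde\omega(g,\mathbf v)=\omega(q)+O(1/J)$. A row of $\tilde\omega$ depends only on $\tilde d_1,\tilde d_2$ and on $d_1,d_2$ modulo $b$. So $\tilde\omega$ has $O(J^6b^2)=O(J^8)$ distinct rows.

Define $\mathbf M(g,\mathbf v)=\tilde\omega(g,\mathbf v)\tilde A(g,\mathbf v)$ on $\mathcal G\times\mathcal V$. On a set of $g$ sharing the same row of $\tilde\omega$, this is a submatrix of $\tilde A$ multiplied by a diagonal matrix, and so has rank at most $Y$. The rank of $\mathbf M$ therefore satisfies
$$\Theta\ll J^8Y\ll J^{11}M/G^2.$$
By (9) and (15), $\mathbf M$ differs from the matrix $\omega(q)A(a/q)$ by $O(J^{-1}Q\|\alpha\|)$ in norm. In particular $\|\mathbf M\|\ll Q\|\alpha\|$. By Cauchy–Schwarz and (14), replacing $\omega(q)A(a/q)$ by $\mathbf M(g,\mathbf v)$ costs $O(J^{-1}Q^2\|\alpha\|N^{1/2})$, which is acceptable in (13).

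#### 4.4.5. Conclusion

We are left with
$$\mathcal T'=\sum_{g\in\mathcal G}\sum_{\mathbf v\in\mathcal V}\mathbf M(g,\mathbf v)\sum_n\beta_n\psi_n(g\mathbf v).$$
Proposition 10 gives
$$\begin{aligned}|\mathcal T'|^2&\lesssim Q^2\|\alpha\|^2\,J^2N^2\big(N\Theta+J^{3/2}G^2\Theta^{1/2}\big)\\&\ll Q^2\|\alpha\|^2N\Big(J^{13}\frac{N^2M}{G^2}+J^9NGM^{1/2}\Big).\end{aligned}$$
By (12) and $G^2\ge Q$,
$$\frac{N^2M}{G^2}=\frac{Q^4}{J^{99}G^4}\le\frac{Q^2}{J^{99}},\qquad NGM^{1/2}=\frac{Q^2}{J^{99/2}}.$$
Thus $\mathcal T'\lesssim J^{-20}Q^2\|\alpha\|N^{1/2}$. This proves (13), and hence Proposition 13. ∎

### 4.5. Proof of Proposition 4

The sums $T_{\mathrm{II}}$ of Corollary 12 have $Q^{1/3}\ll N\ll Q^{2/3}$ and $MN\ll Q^{7/3-2\eta}$. Therefore
$$M\ll Q^{2-2\eta},\qquad MN^2\ll Q^{3-2\eta}.$$
Proposition 13 applies, and gives $T_{\mathrm{II}}\ll Q^{2-\delta}X^{1/2}$. Together with (7) and (8), this proves (5) for $b\le Q^\delta$, once $\delta$ is small enough in terms of $\eta$. ∎
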